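\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\Cy}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\D}{\mathrm D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\begin{document}
\title[Nonlinear energy diffusion]{Nonlinear energy diffusion for a chain of anharmonic oscillators with noise on the momenta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a chain of anharmonic oscillators perturbed by random exchanges of kinetic energy between neighbours. The noise does not act on the positions. For initial states far from equilibrium, we prove that every diffusive scaling limit of the stretch and energy profiles solves a nonlinear parabolic system, and that the heat current obeys Fourier's law with the Green--Kubo conductivity. If the potential is even and the initial stretch vanishes, the energy profile converges to the unique solution of the nonlinear heat equation. The proof uses no sector condition and no smallness of the anharmonicity.
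\end{abstract}
\maketitle

\section{Introduction}

The heat equation is expected to emerge from the Hamiltonian dynamics of a nonlinear lattice when space and time are rescaled diffusively. No proof is known for a deterministic chain of oscillators \cite{BLR}. A much studied intermediate problem is to add a local noise that conserves the energy. The usual choice is a noise acting only on the momenta, so that potential energy can be moved only by the mechanical forces.

Let $p_i$ be the momentum of particle $i$, and $r_i$ the stretch of the spring joining it to particle $i-1$. The Hamiltonian equations are
\[
\dot r_i=p_i-p_{i-1},\qquad \dot p_i=V'(r_{i+1})-V'(r_i).
\]
We add the noise of Bernardin and Olla \cite{BO1}: each pair $(p_i,p_{i+1})$ performs a Brownian motion, of strength $\gamma>0$, on its circle of constant kinetic energy. Length and energy are conserved, and their macroscopic densities $\mathsf r,\mathsf e$ should satisfy
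\begin{equation}\label{pde}
\partial_t\mathsf r=\frac1\gamma\,\partial_x^2\tau,\qquad
\partial_t\mathsf e=\partial_x\big(\kappa\,\partial_xT\big)+\frac1{2\gamma}\,\partial_x^2(\tau^2).
\end{equation}
Here the temperature $T$, the tension $\tau$ and the conductivity $\kappa$ are functions of $(\mathsf r,\mathsf e)$. For the related noise that flips the velocities, this system is predicted by linear response \cite{BO2}, and its derivation is posed as an open problem in \cite{OSi,O}.

Diffusive limits of this kind are known for harmonic chains, where the currents can be decomposed explicitly \cite{B,S,KOS1,KOS2}. For anharmonic chains there are results in the hyperbolic scale \cite{BEO}, in a weak coupling limit \cite{LO}, and on the existence of the Green--Kubo coefficient for velocity flips \cite{BO2}. The closest work is that of Olla and Sasada \cite{OS}. They obtain the linearized heat equation for the fluctuations in equilibrium, with a noise that also acts on the positions and with $V''$ nearly constant. They leave open the nonlinear equation, which is still listed as open in the recent account \cite{KOS2}.

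In this article we derive \eqref{pde} for every $\gamma>0$, from any initial law with entropy proportional to the volume. The potential is uniformly convex and $V''$ has a limit at infinity. There are two obstacles to overcome.

The first is that the energy current is not a gradient. Varadhan's method \cite{V}, in the non-reversible form used in \cite{OS}, needs a spectral gap for the noise and a sector condition. These are not available for a noise that leaves all functions of the positions invariant. We replace them by a Liouville theorem: a stationary linearized state with finite dissipation is determined by its gradients of temperature and tension. We prove it by comparing the dissipation inside a long box with the flux through its ends. The flux is controlled by a Poincar\'e inequality for the full generator, with the diffusive dependence on the length of the box. Averaging over the position of the ends is Varadhan's idea, and weighted conditional expectations at the ends appear in \cite{H,OS}. The use of an elliptic problem in the positions and of Bochner's formula comes from hypocoercivity \cite{DMS,AAMN}; here it has to be carried out on microcanonical surfaces.

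The second obstacle is that the current is as large as the energy, so the entropy bound does not allow one to truncate it. We obtain higher moments from the dissipation. This is a microscopic analogue of the one-dimensional temperature estimates for compressible fluids \cite{KS}. An exact identity then reduces the current to a part that can be truncated.

We prove that $\kappa$ is continuous, but not that it is smooth, and we do not prove uniqueness for \eqref{pde}. For general data the convergence is therefore along subsequences. For even $V$ and zero initial stretch, the system reduces to the nonlinear heat equation and the whole sequence converges. Potentials of superquadratic growth and pure velocity flips are not covered.

Section \ref{s:model} states the results. Section \ref{s:strategy} deduces them from moment bounds (Section \ref{s:mom}), local equilibrium (Section \ref{s:le}), the Liouville theorem (Section \ref{s:closed}) and a formula for $\kappa$ (Section \ref{s:kappa}). The Poincar\'e inequality is proved in Section \ref{s:poin}.

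\section{Model and results}\label{s:model}

We assume that $V$ is smooth and that
\begin{enumerate}[(i)]
\item $V(0)=V'(0)=0$ and $0<\delta_-\le V''\le\delta_+<\infty$;
\item $V''(r)$ has a limit $v_\infty$ as $|r|\to\infty$.
\end{enumerate}
An example is $V(r)=r^2/2+a\log\cosh r$, for any $a>-1$. Assumption (ii) is needed only to truncate large energies. We write $V_i'=V'(r_i)$, $V_i''=V''(r_i)$ and $\E_i=p_i^2/2+V(r_i)$.

Let $\T=\R/\Z$ and $\T_N=\Z/N\Z$. The generator is
\[
L=A+\gamma S,\qquad A=\sum_iZ_i,\qquad S=\frac12\sum_iX_i^2,
\]
where, with $\partial_i=\partial_{r_i}-\partial_{r_{i+1}}$,
\[
Z_i=p_i\partial_i+(V'_{i+1}-V'_i)\partial_{p_i},\qquad
X_i=p_{i+1}\partial_{p_i}-p_i\partial_{p_{i+1}}.
\]
We use the same notation on $\T_N$ and on $\Z$. We have $Lr_i=p_i-p_{i-1}$ and $L\E_i=W_{i-1}-W_i$, with energy current
\[
W_i=-p_iV'_{i+1}-\frac\gamma2(p_{i+1}^2-p_i^2).
\]

For $T>0$ and $\tau\in\R$, let $\nu_{T,\tau}$ be the product probability measure with marginals proportional to $e^{-(\E_i-\tau r_i)/T}dr_idp_i$. We denote its expectation and scalar product by $\la\cdot\ra$ and $\la\cdot,\cdot\ra$, and its $L^2$ norm by $\|\cdot\|$. The fields $X_i$ and $Z_i$ are antisymmetric for this scalar product, and $\la V_0'\ra=\tau$. The map
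\[
u(T,\tau)=(\mathsf r,\mathsf e)=(\la r_0\ra,\la\E_0\ra)
\]
is a diffeomorphism onto $\mathcal O=\{\mathsf e>V(\mathsf r)\}$.

\begin{theorem}\label{t:gk}
Let $J_N=-\sum_{i\in\T_N}p_i(V'_{i+1}-\tau)$. The Green--Kubo limit
\begin{equation}\label{gk}
\kappa(T,\tau)=\frac\gamma2+\lim_{N\to\infty,\ \lambda\downarrow0}\frac1{NT^2}\la J_N,(\lambda-L)^{-1}J_N\ra
\end{equation}
exists as a double limit. The function $\kappa$ is continuous, and $\frac\gamma2\le\kappa\le\frac\gamma2+\frac{2\delta_+}\gamma$.
\end{theorem}

Fix $t_*>0$. Let $\omega_t=(r_i(t),p_i(t))_{i\in\T_N}$ be the process generated by $N^2L$, with initial law $\mu_N$, and set
\[
\pi_t^N=\frac1N\sum_{i\in\T_N}\big(r_i(t),\E_i(t)\big)\,\delta_{i/N}.
\]
We assume that the relative entropy of $\mu_N$ with respect to $\nu_{1,0}$ is at most $C_0N$. We also assume that $\pi_0^N$ converges weakly in probability to $u_0(x)dx$, where $u_0=(\mathsf r_0,\mathsf e_0)$ is integrable. Local Gibbs measures with continuous profiles satisfy both conditions.

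A \emph{weak solution} of \eqref{pde} is a pair of functions $T>0$ and $\tau$ on $[0,t_*]\times\T$ such that $\mathsf e\in L^\infty_tL^1_x$, $T\in L^2$,
\[
\iint\Big\{\frac{(\partial_xT)^2}{T^2}+\frac{(\partial_x\tau)^2}{T}\Big\}dx\,dt<\infty,
\]
and \eqref{pde} holds in the sense of distributions with initial datum $u_0$. Let $\theta_i$ be the shift that raises all indices by $i$.

\begin{theorem}\label{t:main}
The random measures $dt\,\pi^N_t(dx)$ are tight. Every limit in law has the form $u(T,\tau)\,dt\,dx$, where $(T,\tau)$ is almost surely a weak solution of \eqref{pde} with the conductivity \eqref{gk}. Along the corresponding subsequence, for smooth $H$ and bounded continuous local $\phi$, we have jointly in law
\begin{align}
\int_0^{t_*}\frac1N\sum_iH(t,\tfrac iN)\,\theta_i\phi(\omega_t)\,dt&\longrightarrow\iint H\,\la\phi\ra_{T(t,x),\tau(t,x)},\label{loceq}\\
\int_0^{t_*}\sum_iH(t,\tfrac iN)\,W_i(\omega_t)\,dt&\longrightarrow-\iint H\,\kappa\,\partial_xT+\frac1{2\gamma}\iint\tau^2\partial_xH.\label{fourier}
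\end{align}
\end{theorem}

The first term in \eqref{fourier} is Fourier's law. The second is the work of the tension.

\begin{theorem}\label{t:heat}
Suppose in addition that $V$ is even and $\mathsf r_0=0$. Then the equation
\begin{equation}\label{heat}
\partial_t\,\mathsf e(T,0)=\partial_x^2\Phi(T),\qquad\Phi(T)=\int_0^T\kappa(s,0)\,ds,
\end{equation}
with initial energy $\mathsf e_0$, has a unique solution $T\in L^2([0,t_*]\times\T)$. For every $t\le t_*$, $\pi_t^N$ converges weakly in probability to $(0,\mathsf e_t)$, where $\mathsf e_t$ is the weakly continuous version of $\mathsf e(T(t,x),0)\,dx$.
\end{theorem}

\section{Strategy of the proof of the main theorem}\label{s:strategy}

We condition $\mu_N$ on the event $\sum\E_i\le C_1N$, whose probability tends to one if $C_1$ is large. The assumptions persist with a larger $C_0$, and the process now lives on a compact set. Constants denoted by $C$ and $c$ do not depend on the size of the system or of the boxes considered. We write
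\[
\M[\phi]=\mathbb E\int_0^{t_*}\frac1N\sum_i\theta_i\phi(\omega_t)\,dt,\qquad
\cR^N(H,\phi)=\int_0^{t_*}\sum_iH(t,\tfrac iN)\,\theta_i\phi(\omega_t)\,dt.
\]
Here $H$ is a smooth function, possibly multiplied by the indicator of a time interval.

Let $\Cy$ be the linear span of the functions that depend on finitely many coordinates and are smooth and compactly supported in those coordinates. Let $\Cy'$ be the space of smooth local functions bounded by $C(1+\sum_{|i|\le k}|p_i|)$ for some $C$ and $k$.

The field $X_i$ generates the rotations of $(p_i,p_{i+1})$. Suppose that $w$ has mean zero on the corresponding circles, which holds if $w$ is odd in $p_i$ or in $p_{i+1}$. Then $w=X_iF$, where $F=X_i^{-1}w$ is the primitive with mean zero. It is as smooth as $w$, it satisfies $\|F\|\le\|w\|$, and on each circle $|F|$ is bounded by the angular integral of $|w|$.

With $\nabla h=\theta_1h-h$, direct computation gives
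\begin{equation}\label{grad}
\nabla p_0^2=X_0(p_0p_1),\qquad \nabla V_0'=Lp_0+\gamma p_0=Lp_0-\gamma X_0p_1.
\end{equation}
It also gives, with $U=V''-v_\infty$,
\begin{equation}\label{fd}
W_0=Lf_*-\nabla h_*+X_0F_*,
\end{equation}
where
\begin{gather*}
f_*=\frac{p_0(V_0'+V_1')}{2\gamma}+\frac{V(r_1)}2,\qquad F_*=-\frac{p_0p_1U(r_1)}{2\gamma},\\
h_*=\frac{(V_0')^2+p_{-1}p_0V_0''-p_0^2U(r_0)}{2\gamma}+\frac{p_0V_0'}2+\frac\gamma2p_0^2.
\end{gather*}
For harmonic $V$ we have $F_*=0$, and \eqref{fd} is an exact decomposition of the kind used in \cite{B}. In general, since $\la(V_0')^2\ra=\tau^2+T\la V_0''\ra$,
\begin{equation}\label{hstar}
\la h_*\ra=\frac{\tau^2}{2\gamma}+\kappa_\infty T,\qquad\kappa_\infty=\frac\gamma2+\frac{v_\infty}{2\gamma}.
\end{equation}

The following two lemmas are proved in Section \ref{s:mom}.

\begin{lemma}\label{l:ent}
Let $F_i^k(t,\omega)$, $i\in\T_N$, $1\le k\le K$, be piecewise continuous in $t$ and $C^1$ in $\omega$. Then
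\begin{equation}\label{ent}
\mathbb E\max_k\int_0^{t_*}\sum_i\Big\{X_iF_i^k-\frac2{\gamma N}(F_i^k)^2\Big\}(t,\omega_t)\,dt\le C_0+\frac{\log K}N.
\end{equation}
In particular,
\begin{equation}\label{cs}
\mathbb E\Big|\int_0^{t_*}\sum_iX_iF_i\,dt\Big|\le C\Big(\mathbb E\int_0^{t_*}\frac1N\sum_iF_i^2\,dt\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{lemma}\label{l:mom}
We have $\M[p_0^4+|r_0|^3]\le C$. Moreover, let $F_*^\ell=F_*\,\zeta((p_0^2+p_1^2)/\ell)$, where $\zeta$ is smooth, compactly supported and equal to $1$ on $[0,1]$. Then
\[
\lim_{\ell\to\infty}\limsup_{N\to\infty}\M[(F_*-F_*^\ell)^2]=0.
\]
\end{lemma}

By It\^o's formula, $\cR^N(H,Lf)$ is a term of order $1/N$ plus a martingale term of variance at most $CN^{-1}\sum_j\M[(X_jf)^2]$. Since $r_i^4\le C\sqrt N|r_i|^3$, Lemma \ref{l:mom} gives $\M[(X_jf_*)^2]\le CN^{1/4}$. Hence
\begin{equation}\label{R1}
\mathbb E|\cR^N(H,Lf)|\to0\qquad\text{for }f\in\Cy,\ f=p_0\text{ and }f=f_*.
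\end{equation}

\begin{lemma}\label{l:le}
The random measures $\Pi^N=dt\,\frac1N\sum_i\delta_{i/N}\otimes\delta_{\omega_{\cdot+i}(t)}$ on $[0,t_*]\times\T\times(\R^2)^\Z$ are tight. Every limit in law has the form $dt\,dx\,\nu_{T(t,x),\tau(t,x)}$, with random functions $T>0$ and $\tau$.
\end{lemma}

This is proved in Section \ref{s:le}. It remains to identify the contribution of $X_0F_*$. We call $\xi\in L^2(\nu_{T,\tau})$ \emph{closed} if
\begin{equation}\label{closed}
Lf+\sum_iX_iF_i=0\quad\Longrightarrow\quad\sum_i\la\theta_i\xi,F_i\ra=0,
\end{equation}
for all $f\in\Cy$ and all finite families $F_i\in\Cy'$. Formally, $\theta_i\xi=X_ig$ for a function $g$ of infinitely many variables with $L^*g=0$. In view of \eqref{grad}, we call
\[
-\la\xi,p_0p_1\ra\qquad\text{and}\qquad\gamma\la\xi,p_1\ra
\]
the \emph{slopes} of $\xi$. They play the role of $\partial_xT$ and $\partial_x\tau$. The main step, carried out in Section \ref{s:closed}, is the following.

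\begin{theorem}\label{t:liou}
A closed $\xi$ whose two slopes vanish is zero.
\end{theorem}

The next proposition is proved in Section \ref{s:kappa}, together with Theorem \ref{t:gk}.

\begin{proposition}\label{p:xi}
For each $(T,\tau)$ there are closed functions $\xi^T$ and $\xi^\tau$ with slopes $(1,0)$ and $(0,1)$. They satisfy $\la\xi^T,F_*\ra=\kappa-\kappa_\infty$ and $\la\xi^\tau,F_*\ra=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take a subsequence along which $\Pi^N$ converges. By Lemmas \ref{l:mom} and \ref{l:le}, \eqref{loceq} holds for every continuous local $\phi$ bounded by a linear function of finitely many energies. Moreover $T\in L^2$ and $\mathsf e\in L^\infty_tL^1_x$. For local $h$ with such a bound, summation by parts gives
\begin{equation}\label{R2}
\cR^N(H,\nabla h)\to-\iint\partial_xH\,\la h\ra.
\end{equation}

By \eqref{cs}, $\cR^N(H,X_0F)$ is tight for $F\in\Cy'$. We pass to a further subsequence and use Skorokhod's representation. We may then assume that it converges almost surely to $\cR(H,F)$, for $H$ and $F$ in any prescribed countable vector spaces over $\mathbb Q$; we take the first to be dense. Apply \eqref{ent} to functions of the form $\sum_\alpha H_\alpha(t,i/N)\theta_iF_\alpha$. Letting $N\to\infty$ and then $K\to\infty$, we obtain
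\[
\mathbb E\sup\Big\{\sum_\alpha\cR(H_\alpha,F_\alpha)-\frac2\gamma\iint\Big\|\sum_\alpha H_\alpha F_\alpha\Big\|^2\Big\}\le C_0.
\]
The supremum is over finite families, and the norm is that of $L^2(\nu_{T(t,x),\tau(t,x)})$. By the Riesz theorem, almost surely there is $\xi(t,x)\in L^2(\nu_{T(t,x),\tau(t,x)})$, with $\iint\|\xi\|^2<\infty$, such that
\begin{equation}\label{R3}
\cR^N(H,X_0F)\to-\iint H\la\xi,F\ra.
\end{equation}
Since $\|F_*\|\le CT$, \eqref{cs} and Lemma \ref{l:mom} extend \eqref{R3} to $F=F_*$.

We claim that $\xi(t,x)$ is closed for almost every $(t,x)$. Given a relation as in \eqref{closed}, let $F=\sum_j\theta_{-j}F_j$. By \eqref{cs} and the smoothness of $H$, the difference $\cR^N(H,X_0F-\sum_jX_jF_j)$ tends to zero. Thus \eqref{R1} gives $\la\xi,F\ra=0$ almost everywhere. Countably many relations suffice. Indeed, the functions $F$ supported in $[-k,k]$ form a separable set for the supremum norm with weight $(1+\sum_{|i|\le k}\E_i)^{-1}$, and this norm controls every $L^2(\nu_{T,\tau})$ norm.

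Next we compute the slopes. From \eqref{grad} and \eqref{R1}--\eqref{R3} we get $\partial_x\tau=\gamma\la\xi,p_1\ra$. Let $\phi_\ell=\ell(1-e^{-p_0^2/\ell})$. The function $X_0^{-1}\nabla\phi_\ell$ belongs to $\Cy'$, is bounded by $C(p_0^2+p_1^2)$, and tends to $p_0p_1$ as $\ell\to\infty$. By \eqref{R2} and \eqref{R3}, $\partial_x\la\phi_\ell\ra=-\la\xi,X_0^{-1}\nabla\phi_\ell\ra$. Since $T\|\xi\|$ is integrable, dominated convergence gives $\partial_xT=-\la\xi,p_0p_1\ra$. In particular $|\partial_xT|\le T\|\xi\|$ and $|\partial_x\tau|\le\gamma\sqrt T\|\xi\|$, as required of a weak solution.

Theorem \ref{t:liou} and Proposition \ref{p:xi} now give
\[
\xi=(\partial_xT)\,\xi^T+(\partial_x\tau)\,\xi^\tau,\qquad\la\xi,F_*\ra=(\kappa-\kappa_\infty)\,\partial_xT.
\]
Together with \eqref{fd} and \eqref{hstar}, this proves \eqref{fourier}. Similarly, \eqref{grad} gives $\cR^N(H,-p_0)\to\gamma^{-1}\iint\tau\,\partial_xH$.

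Finally, apply It\^o's formula to $\int H\,d\pi_t^N$. Its increment consists of the term with $\partial_tH$, a martingale of variance $O(1/N)$, and
\[
\big(\cR^N(\nabla^NH,-p_0),\ \cR^N(\nabla^NH,W_0)\big),\qquad\nabla^NH=N\big(H(\cdot+\tfrac1N)-H\big).
\]
Expand $\nabla^NH=\partial_xH+\frac1{2N}\partial_x^2H+O(N^{-2})$. Only the first term survives, and we obtain \eqref{pde}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:heat}]
For a weak solution, $\mathsf r$ and $\tau$ belong to $L^\infty_tL^2_x$. Since $V$ is even, they have the same sign and vanish together. The first equation gives
\[
\frac{d}{dt}\|\mathsf r\|^2_{H^{-1}}=-\frac2\gamma\int\mathsf r\tau\,dx\le0,
\]
so $\mathsf r=\tau=0$ and $T$ solves \eqref{heat}. The functions $\mathsf e(T,0)$ and $\Phi(T)$ are strictly increasing and bounded by $CT$. The same $H^{-1}$ computation, applied to the difference of two solutions in $L^2$, proves uniqueness. Convergence at time $t$ follows from the last step of the previous proof, with $H$ restricted to $[0,t]$.
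\end{proof}

\section{Moment bounds}\label{s:mom}

\begin{proof}[Proof of Lemma \ref{l:ent}]
Let $Y=\sum_i\{NX_iF_i-\frac2\gamma F_i^2\}$. Under $\nu_{1,0}$, restricted to the invariant set $\{\sum\E_i\le C_1N\}$, integration by parts gives
\[
\la Y,\phi^2\ra\le\frac{\gamma N^2}2\sum_i\|X_i\phi\|^2=-N^2\la\phi,L\phi\ra.
\]
Hence the Feynman--Kac evolution with potential $Y$ contracts $L^2$ (compare \cite[Appendix 1.7]{KL}). So $\exp\int_0^{t_*}Y\,dt$ has equilibrium expectation at most one, and the entropy inequality gives \eqref{ent}. To get \eqref{cs}, apply \eqref{ent} to $\pm BF_i$ and optimize in $B>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mom}]
Let $\sigma$ be the $N$-periodic function equal to $k/N$ for $0\le k<N$. For a sequence $a$ with average $\bar a$, put $Q_j[a]=\sum_i\sigma(j-i)a_i$. Then $Q_j[a]-Q_{j-1}[a]=\bar a-a_j$ and $|Q_j[a]|\le\sum|a_i|$.

\emph{Momenta.} Set $\eta=1-1/N$ and
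\[
F_j=\frac1N\Big\{p_jp_{j+1}Q_j[p^2]-\frac\eta3\big(p_jp_{j+1}^3-p_j^3p_{j+1}\big)\Big\}.
\]
We have
\[
X_jQ_j[p^2]=-2\eta\,p_jp_{j+1},\qquad X_j(p_jp_{j+1}^3-p_j^3p_{j+1})=p_j^4+p_{j+1}^4-6p_j^2p_{j+1}^2.
\]
The mixed terms cancel in the sum, and
\[
\sum_jX_jF_j=\Big(1-\frac{2\eta}3\Big)\frac1N\sum_jp_j^4-\big(\overline{p^2}\big)^2.
\]
Conservation of energy gives $|F_j|\le C(p_j^2+p_{j+1}^2)$. So \eqref{cs} yields $\M[p_0^4]\le C+C\M[p_0^4]^{1/2}$, and $\M[p_0^4]$ is bounded.

\emph{Stretches.} Let $\phi(r)=r\sqrt{1+r^2}$, $Q_j=Q_j[\phi(r)]$ and $f=N^{-1}\sum_jp_jQ_j$. Since $|f|\le CN$, we have $\mathbb E\int Lf\,dt=O(1/N)$. On the other hand,
\[
Lf=\frac1N\sum_jV_j'\big(\phi(r_j)-\bar\phi\big)+\frac1N\sum_jp_j\Big\{-\gamma Q_j+\sum_i\sigma(j-i)\phi'(r_i)(p_i-p_{i-1})\Big\}.
\]
The first term is at least $\delta_-N^{-1}\sum|r_j|^3-C$. In the second, the summands with $i\in\{j,j+1,j+2\}$ contribute at most $CN^{-1}\sum(1+p_j^4+r_j^2)$. The remaining part of the bracket is bounded by $CN$ and does not depend on $p_j$ or $p_{j+1}$. Its contribution is therefore $\sum X_jF_j$ with $|F_j|\le C|p_{j+1}|$. By \eqref{cs}, $\M[|r_0|^3]\le C$.

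\emph{Truncation of $F_*$.} Let $\rho^2=p_0^2+p_1^2$. Since $U$ is bounded and vanishes at infinity, it is enough to prove, for each $B$, that
\begin{equation}\label{trunc}
\lim_{\ell\to\infty}\limsup_N\M\big[\rho^4\,\mathbf 1\{\rho^2\ge\ell,\ |r_1|\le B\}\big]=0.
\end{equation}
Take a bounded smooth $\Xi$ with $\Xi'\ge\mathbf 1_{[-B,B]}$, and let $f=(1+\rho^2)^{5/4}(p_1-p_0)\Xi(r_1)$. As before, $\M[Lf]\to0$. By Young's inequality,
\[
Lf=(1+\rho^2)^{5/4}(p_1-p_0)^2\,\Xi'(r_1)+O\Big(1+\sum_{i=-1}^2(p_i^4+|r_i|^3)\Big).
\]
Thus the region $|p_1-p_0|\ge\epsilon\rho$ contributes at most $C_B\epsilon^{-2}\ell^{-1/4}$ to \eqref{trunc}.

For the remaining sector, take a smooth function $\psi\ge0$ of the angle of $(p_0,p_1)$ that equals one on the sector and has mean $\bar\psi\le C\epsilon$. Then $\rho^4(\psi-\bar\psi)=X_0F$ with $|F|\le C\epsilon\rho^4$. By \eqref{cs} and the bound $\rho^4\le CN^2$,
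\[
\M[\rho^4\psi]\le C\epsilon+C\epsilon\big(N^{-2}\M[\rho^8]\big)^{1/2}\le C\epsilon.
\]
Let $\ell\to\infty$ and then $\epsilon\to0$.
\end{proof}

\section{Local equilibrium}\label{s:le}

We prove Lemma \ref{l:le} along the lines of \cite{FFL,GPV}. Tightness follows from the energy bound. Write a limit as $dt\,dx\,\mu_{t,x}$. Almost surely and for almost every $(t,x)$, the measure $\mu=\mu_{t,x}$ has finite mean energy, and \eqref{cs} and \eqref{R1} give
\[
\mu(X_if)=0,\qquad\mu(Af)=0,\qquad f\in\Cy.
\]
The entropy inequality bounds $\M[\log^-|p_0|]$, so $\mu(p_0=0)=0$.

\emph{Step 1. The measure $\mu$ is a mixture of the $\nu_{T,\tau}$.} It is invariant under rotations of finitely many momenta. By Schoenberg's theorem, given the stretches and $T=\lim k^{-1}\sum_{i=1}^kp_i^2>0$, the momenta are independent centred Gaussians of variance $T$.

Apply $\mu(Af)=0$, after a cutoff in $p_i$, to $f=p_i\phi(r)\psi$. Here $\phi\in\Cy$, and $\psi$ is a compactly supported function of an average of distant $p_j^2$. The terms odd in some momentum drop out, and we find
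\begin{equation}\label{dlr}
\mu\big(T\partial_i\phi+(V'_{i+1}-V'_i)\phi\ \big|\ T\big)=0.
\end{equation}
So on each interval, the conditional law of the stretches multiplied by $e^{\sum V(r_i)/T}$ is invariant under the translations that preserve $\sum r_i$. In particular the stretches are exchangeable. Multiplying $\phi$ by functions of distant stretches, we see that \eqref{dlr} holds for almost every component $\varrho^{\otimes\Z}$ of the de Finetti decomposition. Then $\hat\varrho=e^{V/T}\varrho$ satisfies $\hat\varrho'\otimes\hat\varrho=\hat\varrho\otimes\hat\varrho'$, so it is an exponential. This proves the claim.

\emph{Step 2. Two blocks.} Let $a_i=1-e^{-p_i^2}$ and $c_i=\arctan r_i$. For $3\le y\le2\epsilon N$ we have
\begin{align*}
a_0(a_y-a_3)&=\sum_{j=3}^{y-1}X_j\big(a_0X_j^{-1}(a_{j+1}-a_j)\big),\\
c_0(V'_y-V'_3)&=L\Big(c_0\sum_{j=3}^{y-1}p_j\Big)-\sum_{j=3}^{y-1}X_j\big(p_{j+1}(\gamma c_0-Ac_0)\big).
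\end{align*}
Average these identities over translations. The term with $L$ has $\M$-mean $O(1/N)$. By Schwarz's inequality, the function on which $X_j$ acts is at most $C\sqrt\epsilon(1+|p_{j+1}|)$. So \eqref{cs} shows that both left sides have $\M$-mean $O(\sqrt\epsilon+1/N)$. The same holds with $-y,-3$ in place of $y,3$.

Let a bar denote the average over the sites $1,\dots,k$. Expanding the products, we obtain for $2k\le y\le\epsilon N$
\[
\M[(\bar a-\theta_y\bar a)^2]+\big|\M[(\bar c-\theta_y\bar c)(\overline{V'}-\theta_y\overline{V'})]\big|\le C\big(\sqrt\epsilon+k^{-1}+N^{-1}\big).
\]
By Step 1, as $N\to\infty$ and then $k\to\infty$, the averages over each block become equilibrium values at some random $(T,\tau)$. Now $\la a_0\ra$ is strictly increasing in $T$, and $\la c_0\ra$ is strictly increasing in $\tau$ at fixed $T$. Hence, as $\epsilon\to0$, the two blocks have the same parameters in every joint limit law. Let $\bar u_k$ be the block average of $(r_i,\E_i)$. Lemma \ref{l:mom} gives uniform integrability, and so
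\begin{equation}\label{two}
\lim_{\epsilon\to0}\limsup_{k\to\infty}\limsup_{N\to\infty}\sup_{2k\le y\le\epsilon N}\M\big[|\bar u_k-\theta_y\bar u_k|\big]=0.
\end{equation}

\emph{Step 3. The mixture is trivial.} Write the two currents by means of \eqref{grad} and \eqref{fd}. From \eqref{cs}, \eqref{R1} and $\M[F_*^2]\le C$ we get, for smooth $H(x)$,
\[
\limsup_N\int_0^{t_*-\delta}\mathbb E\Big|\int H\,d(\pi^N_{t+\delta}-\pi_t^N)\Big|\,dt\le C_H\sqrt\delta.
\]
Combine this with \eqref{two}. We may replace $\theta_i\bar u_k(\omega_t)$, in mean, by the mollification of $\pi^N$ at $(t,i/N)$ on scale $\epsilon$ in space and $\delta$ in time. The error vanishes as $N\to\infty$, $k\to\infty$, $\delta\to0$ and $\epsilon\to0$, in this order. The mollification converges jointly with $\Pi^N$. In the limit, therefore, $\lim_k\bar u_k$ is $\mu_{t,x}$-almost surely equal to its mean. \qed

\section{Closed forms}\label{s:closed}

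In this section we fix $\nu=\nu_{T,\tau}$ and prove Theorem \ref{t:liou}. Let $\xi$ be closed with zero slopes. By \eqref{closed}, the formula
\[
\Lambda\Big(Lf+\sum_iX_iF_i\Big)=-\sum_i\la\theta_i\xi,F_i\ra,\qquad f\in\Cy,\ F_i\in\Cy',
\]
defines a linear functional.

Consider the box with coordinates $r_1,\dots,r_{\ell+1}$ and $p_1,\dots,p_\ell$. Let $R$ be its length and $E$ its energy. Fix $\chi_0\in C_c^\infty(\mathcal O)$, with values in $[0,1]$ and equal to one near $u(T,\tau)$, and put $\chi=\chi_0(R/\ell,E/\ell)$. The next result is proved in Section \ref{s:poin}.

\begin{proposition}\label{p:poin}
Let $\ell$ be large, and let $w\in L^2(\nu)$ be a smooth function of $(r_i,p_i)$, $\ell/4\le i\le3\ell/4$. There are $f\in\Cy$ and finitely many $F_i\in\Cy'$ such that
\[
\chi\,\big(w-\la w\,|\,R,E\ra\big)=Lf+\sum_iX_iF_i,\qquad\sum_i\|F_i\|\le C\ell^{3/2}\|w\|.
\]
\end{proposition}

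We use it to construct an approximate potential for $\xi$.

\begin{lemma}\label{l:g}
For large $n$ there is a function $g$ of the sites $|i|\le5n$ with the following properties, uniformly for $|i|\le4n$. Sums over $b$ are over $|b|\le4n$.
\begin{enumerate}[(a)]
\item $\|g\|^2+n^{-1}\sum_b\|p_bg\|^2\le Cn^3$.
\item $\|X_ig-\theta_i\xi\|=o(1)$ and $\sum_b\|p_bX_ig\|^2\le Cn$.
\item $|\la g,Lf\ra|\le C\|f\|/n$, if $f$ is a smooth function of the sites in $[-4n,4n]$ with $f,Lf\in L^2$.
\item $\la g,p_i^2-T\ra=o(n)$ and $\la g,V_i'-\tau\ra=o(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\ell=20n$ and centre the box at the origin. By Proposition \ref{p:poin}, the formula
\[
\la g,w\ra=\Lambda\big(\chi(w-\la w|R,E\ra)\big)
\]
defines a function $g$ of the sites $|i|\le5n$, with $\|g\|\le Cn^{3/2}$. It vanishes when the energy of these sites exceeds $Cn$, which gives (a). Testing with $w=X_iF$ shows that $X_ig$ is the conditional expectation of $\chi\,\theta_i\xi$ given these sites. Since $\chi\to1$ in probability, (b) follows.

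For (c), we have $\la Lf|R,E\ra=0$. The difference $\chi Lf-L(\chi f)$ comes only from the two fields $Z_j$ and the two fields $X_j$ that straddle the ends of the box. It is a sum of four terms $X_jF$. Up to a constant, each $F$ is the product of $f$, an outside momentum, and a derivative of $\chi$ in an end coordinate $z$. This derivative is at most $C(1+|z|)/n$, and $z$ is independent of $f$. This proves (c).

By \eqref{grad}, (b), (c) and the vanishing of the slopes, both sequences in (d) have increments $o(1)$. Their averages over $|i|\le4n$ are $O(n)$, by (a). We now subtract from $g$ the centred version of $\sum_{|i|\le5n}(c_1r_i+c_2\E_i)$. This changes the two sequences by $c_2T^2$ and $c_1T+c_2T\tau$. So we can achieve (d) with $c_1,c_2=O(n)$, and (a)--(c) are preserved.
\end{proof}

By (a), the sum in the next lemma is $O(n^2)$. We need a little more.

\begin{lemma}\label{l:bg}
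If $\phi\in L^2(\nu)$ is local with mean zero, then $\sum_{n<m\le2n}\la g,\theta_m\phi\ra=o(n^2)$. The same holds for $-2n\le m<-n$.
\end{lemma}

\begin{proof}
Divide the sum by $n^2$. If $\phi$ is supported in an interval $I$, the result is at most $C|I|^{1/2}\|\phi\|$. Let $\Psi$ be a limit point of these functionals. It is translation invariant, and on $I$ it is represented by a centred function $\psi_I$ with $\|\psi_I\|^2\le C|I|$. By (b) and (c), $\Psi$ vanishes on $X_if$ and $Af$, for smooth local $f$ of polynomial growth together with its derivatives. By (d) it vanishes on $p_0^2-T$ and $V_0'-\tau$.

Expand $\psi_I$ in its orthogonal Hoeffding components, indexed by finite sets of coordinates. These components do not depend on $I$. Since $\psi_I$ is invariant under rotations of the momenta, their norms are invariant under translations and under permutations of the momenta. A set containing a momentum and any other coordinate has at least $c|I|^2$ such copies in $I$, so its component is zero. Thus
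\[
\psi_I=\sum_{i\in I}\psi(p_i)+\psi'_I(r).
\]
Rotation invariance forces $\psi$ to be a multiple of $p^2-T$, and then $\psi=0$.

The identity $\Psi(A(p_i\phi(r)))=0$ now says that $\partial_i\psi'_I=0$ whenever $i,i+1\in I$. So $\psi_I'$ is a function of $\sum_Ir_i$, and in particular it is symmetric. The same counting shows that it is a sum of functions of one stretch. Hence it is affine in $\sum_I r_i$, and it vanishes because $\Psi(V_0'-\tau)=0$.
\end{proof}

We want to test (c) with $g$ itself, cut off to a smaller box. An ordinary conditional expectation will not do. It creates a derivative in the last momentum $p_b$, which $X_b$ does not control where $p_{b+1}=0$. We therefore cut at a random place, chosen so that $p_{b+1}$ avoids zero.

Let $s(p)=e^{-p^2}$, $\alpha_1=\|s\|$ and $\alpha_2=\|s\|/\la s\ra$. Note that $\alpha_1\alpha_2<1$. For $n<m\le2n$ and $k\ge1$, put $b=m-k$ and
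\[
t_k=s(p_{b+1})\cdots s(p_m),\qquad t_0=1,\qquad w_k=t_{k-1}-t_k.
\]
Thus $w_k$ contains the factor $1-s(p_{b+1})$. We suppress the dependence on $m$. With $\F_b=\sigma(r_i,p_i:i\le b)$ and $\bar k=\lfloor n/4\rfloor$, define
\[
Q_k\phi=\frac{\la w_k\phi\,|\,\F_b\ra}{\la w_k\ra},\qquad P^+=\frac1n\sum_{n<m\le2n}\sum_{k=1}^{\bar k}w_kQ_k.
\]
The operator $P^+$ is symmetric and preserves positivity. Also $P^+1\le1$, and $\|1-P^+1\|$ is exponentially small in $n$. In particular $P^+$ is a contraction. Let $P^-$ be its image under the reflection $p_i\mapsto-p_{-i}$, $r_i\mapsto r_{1-i}$, which preserves $L$ and $\nu$. The two operators act on different coordinates. Set
\[
g_k=Q_kP^-g,\qquad Y_k=g_k-g_{k+1},\qquad\tilde Y_k=Q_k\big((V'_{b+1}-\tau)g\big).
\]

\begin{lemma}\label{l:Y}
For $k\le\bar k$, and for $Y=Y_k$ or $Y=\tilde Y_k$,
\[
\frac1n\sum_m\big(\|Y\|^2+\|\partial_{p_b}Y\|^2+\|p_bY\|^2\big)\le Ck^2\alpha_2^{2k}n^2.
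\]
\end{lemma}

\begin{proof}
Let $g'=P^-g$ and $\upsilon=1$ in the first case, and $g'=g$ and $\upsilon=V'_{b+1}-\tau$ in the second. Then $Y$ depends on $g'$ only through $\la g'|\F_m\ra-\la g'|\F_{b-1}\ra$, and $\|Y\|$ is at most $C\alpha_2^k$ times the norm of this difference. Orthogonality of martingale increments and (a) bound the first term. The third is controlled by the first two, by Gaussian integration by parts.

For the second, note that $\partial_{p_b}Y_k=\partial_{p_b}g_k$. Write $\partial_p^*=p/T-\partial_p$. The definition of $X_b$ gives
\begin{equation}\label{dp}
\partial_{p_b}\la w_k\upsilon g'|\F_b\ra=\Big\la\frac{w_k\upsilon}{p_{b+1}}X_bg'\,\Big|\,\F_b\Big\ra+p_b\la\upsilon\phi g'|\F_b\ra,\qquad\phi=\partial^*_{p_{b+1}}\frac{w_k}{p_{b+1}}.
\end{equation}
The first term has norm at most $C\alpha_1^k$. The function $\phi$ has mean zero, is even in each of $p_{b+1},\dots,p_m$, and satisfies $\|\phi\|\le C\alpha_1^k$.

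We compare $\phi$ with $\bar\phi=n^{-1}\sum_{d=1}^n\theta_d\phi$, for which $\|\bar\phi\|^2\le2k\|\phi\|^2/n$. The shift $\theta_d\phi$ is obtained from $\phi$ by quarter turns of neighbouring momenta, each bond being used at most $k$ times. Hence
\[
|\la\upsilon\phi g'|\F_b\ra|\le C\|\bar\phi\|\,\la g'^2|\F_b\ra^{1/2}+Ck\|\phi\|\sum_{b<j\le3n}\la(X_jg')^2|\F_b\ra^{1/2}.
\]
Multiply by $p_b$, square, integrate and average over $m$. By (a) and (b) the result is at most $Ck^2\|\phi\|^2n^2$. Division by $\la w_k\ra^2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:liou}]
\emph{Step 1. The energy identity.} Each summand of $P^-P^+g$ has the form $w^-w^+\hat g$. Here $w^\pm$ are the two weights, and $\hat g$ is a function of $p_a,r_{a+1},\dots,r_b,p_b$, where $a$ is the left cut. By (b) and \eqref{dp}, the derivatives $\partial_{p_a}\hat g$, $\partial_{p_b}\hat g$ and $X_i\hat g$, $a\le i<b$, are in $L^2$. On functions of these coordinates,
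\[
A=A_{ab}+(V'_{b+1}-\tau)\partial_{p_b}-(V_a'-\tau)\partial_{p_a},
\]
where $A_{ab}$ is the Liouville field of the finite chain under tension $\tau$. It is antisymmetric, so its contribution $\la w^-w^+\ra\la\hat g,A_{ab}\hat g\ra$ to $\la g,LP^-P^+g\ra$ is formally zero.

To justify this, replace $\hat g$ by $\varrho^{-1/2}\zeta J^2\zeta\varrho^{1/2}\hat g$. Here $\varrho$ is the density of $\nu$ in these coordinates, $\zeta$ is a cutoff in the Hamiltonian of $A_{ab}$, and $J$ is convolution with an even mollifier. Both $\varrho$ and $\zeta$ are annihilated by $A_{ab}$ and by the inner $X_i$. Remove the mollifier and then the cutoff. By Friedrichs' commutator lemma, the contribution of $A_{ab}$ tends to zero, and $\hat g$ converges in $L^2$ with the derivatives listed above.

Thus (a) and (c) give
\begin{equation}\label{flux}
\mathcal D+\mathcal B^++\mathcal B^-=O(\sqrt n).
\end{equation}
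The bulk term $\mathcal D$ collects the terms $\frac\gamma2\la X_ig,w^-w^+X_i\hat g\ra$ with $a\le i<b$. Each is nonnegative, since $X_i$ commutes with the weighted conditional expectation. For a fixed $|i|\le n/2$ they add up to
\[
\frac\gamma2\la X_ig,P^-P^+X_ig\ra=\frac\gamma2\|\xi\|^2+o(1).
\]
Therefore
\begin{equation}\label{bulk}
\mathcal D\ge\frac\gamma2\,n\big(\|\xi\|^2-o(1)\big).
\end{equation}
The right boundary term $\mathcal B^+$ is the average over $m$ of
\begin{equation}\label{bdry}
\begin{split}
\sum_{k=1}^{\bar k}\Big\{&\frac\gamma2\la X_bg,w_kp_{b+1}\partial_{p_b}g_k\ra-\la w_k\ra\la\tilde Y_k,\partial_{p_b}g_k\ra\\
&+\frac\gamma2\sum_{i=b}^m\la X_ig,g_kX_iw_k\ra-\la g,g_kAw_k\ra\Big\},
\end{split}
\end{equation}
and $\mathcal B^-$ is its mirror image. It remains to show that $\mathcal B^+=o(n)$.

\emph{Step 2. Rearranging the boundary term.} Let $O_i$ be the projection on the functions odd in $p_i$. Extend $X_i^{-1}$ by zero to the kernel of $X_i$. Then $O_ig=O_iX_i^{-1}X_ig$, so (b) gives
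\[
O_ig=\theta_iO_0X_0^{-1}\xi+o(1)\quad\text{in }L^2.
\]
By parity in $p_b$, the second term of \eqref{bdry} involves
\[
\la\tilde Y_k,\partial_{p_b}g_k\ra=\la O_b\tilde Y_k,\partial_{p_b}Y_k\ra+\la\partial_{p_b}^*\tilde Y_k,O_bg_k\ra.
\]
In the second line of \eqref{bdry} we sum by parts. For $B=X_i$ or $B=A$,
\[
\sum_{k=1}^{\bar k}g_k\,Bw_k=-\sum_{k<\bar k}Y_k\,Bt_k-g_{\bar k}\,Bt_{\bar k}.
\]
The last term contributes at most $n^C(\alpha_1\alpha_2)^{\bar k}$. In $At_k=\sum_{i=b+1}^m(V'_{i+1}-V_i')\partial_{p_i}t_k$, the $i$-th summand is odd in $p_i$, while $Y_k$ does not depend on $p_i$. So in its pairing with $g$ we may replace $g$ by $O_ig$. Among the functions $X_it_k$, only $X_bt_k=-p_b\partial_{p_{b+1}}t_k$ involves a coordinate of $\F_b$.

Consequently, for each $k$ we are left with $O(k)$ terms of the form $\la\zeta_{m,k},Y'_{m,k}\ra$, where
\[
Y'_{m,k}\in\{Y_k,\ p_bY_k,\ \partial_{p_b}Y_k,\ \partial^*_{p_b}\tilde Y_k\}.
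\]
The factor $\zeta_{m,k}$ is obtained from $X_ig$, $O_ig$ or $P^-O_bg$, with $b\le i\le m$, by multiplying by a function of the sites to the right of $b$ and conditioning on $\F_b$. That function has norm at most $C\alpha_1^k$, so $\|\zeta_{m,k}\|\le C\alpha_1^k$. By Lemma \ref{l:Y}, the index $k$ contributes at most $Ck^2(\alpha_1\alpha_2)^kn$ to $\mathcal B^+$. This is summable, so it suffices to treat a fixed $k$.

\emph{Step 3. Conclusion.} For fixed $k$, (b) gives $\zeta_{m,k}=\theta_m\zeta_k+o(1)$ in $L^2$, uniformly in $m$, with $\zeta_k$ independent of $n$. By Lemma \ref{l:Y}, we may replace $\zeta_k$ by an $\F_{-k}$-measurable function $\zeta\in\Cy$, at the cost of an arbitrarily small multiple of $n$.

Now move the conditional expectations and derivatives in $Y'_{m,k}$ onto $\theta_m\zeta$. The pairing becomes $\la\theta_m\phi,g\ra$ or $\la\theta_m\phi,P^-g\ra$, for a fixed local $\phi\in L^2$. This $\phi$ has mean zero, because $Y'_{m,k}$ vanishes when $g$, respectively $P^-g$, is replaced by a constant. We may drop $P^-$, since $P^-\theta_m\phi=(P^-1)\,\theta_m\phi$. By Lemma \ref{l:bg} the average over $m$ is $o(n)$.

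Hence $\mathcal B^\pm=o(n)$, and \eqref{flux} and \eqref{bulk} give $\xi=0$.
\end{proof}

\section{Diffusion coefficient}\label{s:kappa}

We prove Proposition \ref{p:xi} and Theorem \ref{t:gk}. The function $g=T^{-1}\sum_{|i|\le n}(ir_i+p_i/\gamma)$ satisfies $\la g,Lf\ra=0$ for any fixed local $f$, once $n$ is large. Hence
\[
\xi^\tau=X_0g=\frac{p_1-p_0}{\gamma T}
\]
is closed. Its slopes are $(0,1)$, and $\la\xi^\tau,F_*\ra=0$ by parity.

To construct $\xi^T$, work on $\T_N$ and let $\psi=-(\lambda-L^*)^{-1}J_N$, where $L^*=-A+\gamma S$. This function is translation invariant. We have $J_N=\sum_iX_i\big(p_{i+1}(V'_{i+1}-\tau)\big)$ and $\|p_1(V_1'-\tau)\|^2\le\delta_+T^2$. Therefore
\begin{equation}\label{res}
\lambda\|\psi\|^2+\frac{\gamma N}2\|X_0\psi\|^2=-\la\psi,J_N\ra\le NT\sqrt{\delta_+}\,\|X_0\psi\|.
\end{equation}
Let $\kappa_{N,\lambda}$ be the right side of \eqref{gk} before taking the limit. By \eqref{res} it satisfies the bounds of Theorem \ref{t:gk}. Moreover $\|X_0\psi\|\le2T\sqrt{\delta_+}/\gamma$ and $\lambda\|\psi\|^2\le CN$. Set
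\[
g=T^{-2}\Big(\psi+\sum_{|i|<N/2}i\,(\E_i-\tau r_i)\Big).
\]
For fixed $f\in\Cy$, or $f=f_*$, and for large $N$,
\[
T^2\la g,Lf\ra=\lambda\la\psi,f\ra=\frac\lambda N\Big\la\psi,\sum_i\theta_i(f-\la f\ra)\Big\ra=O(\sqrt\lambda).
\]
Also $X_ig=\theta_iX_0g$ for fixed $i$. So every weak limit point of $X_0g$, as $N\to\infty$ and $\lambda\to0$, is closed.

For local $h$ we have $\la g,\nabla h\ra=\partial_T\la h\ra$, so the first slope is $\la g,\nabla p_0^2\ra=1$. The function $\sum p_i$ is an eigenfunction of $L$ and is orthogonal to $J_N$. Hence $\la g,p_0\ra=0$, and the second slope is zero. By Theorem \ref{t:liou} there is only one limit point, which we call $\xi^T$.

The definitions give $\la g,W_0\ra=-\kappa_{N,\lambda}$. Pairing \eqref{fd} with $g$ and using \eqref{hstar}, we get
\[
\kappa_{N,\lambda}=\kappa_\infty+\la X_0g,F_*\ra+O(\sqrt\lambda)\longrightarrow\kappa_\infty+\la\xi^T,F_*\ra.
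\]

It remains to prove continuity. Let $\mathcal K$ be the space of the functions $\sum\theta_{-i}F_i$ arising from relations \eqref{closed}. It does not depend on $(T,\tau)$. By Theorem \ref{t:liou}, $\mathcal K$, $p_1$ and $p_0p_1$ span a dense subspace of $L^2(\nu_{T,\tau})$. So we can write
\[
F_*=F^{\mathcal K}+c_1p_1-c_2p_0p_1+F,\qquad F^{\mathcal K}\in\mathcal K,\quad\|F\|<\epsilon.
\]
The function $F$ is local with polynomial growth, so $\|F\|<\epsilon$ also holds for nearby parameters. For these parameters $|\kappa-\kappa_\infty-c_2|\le\epsilon\|\xi^T\|$, and $\|\xi^T\|$ is locally bounded. \qed

\section{Poincar\'e inequality}\label{s:poin}

We prove Proposition \ref{p:poin}. Let
\[
\U=\sum_{i=1}^{\ell+1}V(r_i),\qquad K=E-\U=\frac12\sum_{i=1}^\ell p_i^2,\qquad\Theta=\frac{2K}\ell.
\]
On the support of $\chi$ we have $\Theta\le C$ and $|p_i|+|V_i'|\le C\sqrt\ell$. We also have $E-\min\U\ge c\ell$, where the minimum is taken at fixed $R$. We write $\|\cdot\|_*$ for the $L^2(\nu)$ norm restricted to this support.

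\emph{Step 1. Averaging over the momenta.} We use the spectral gap of Kac's walk \cite{J}. On a sphere in $\R^\ell$ it states that
\[
\operatorname{Var}\phi\le\frac C\ell\sum_{i<j}\|\phi-P_{ij}\phi\|^2,
\]
where $P_{ij}$ averages over the rotations of $(p_i,p_j)$. Such a rotation is conjugate to a rotation of neighbours by a product of quarter turns. So, as in \cite[Appendix A]{H},
\[
\|\phi-P_{ij}\phi\|\le C\sum_{i\le k<j}\|X_k\phi\|,\qquad\operatorname{Var}\phi\le C\ell^2\sum_{k<\ell}\|X_k\phi\|^2.
\]
Inverting $\sum_{k<\ell}X_k^2$, we obtain the following. If $\phi$ is smooth, compactly supported and has mean zero on the spheres, then $\phi=\sum X_kF_k$ with $\sum\|F_k\|\le C\ell^{3/2}\|\phi\|$. The $F_k$ are smooth because the inverse is bounded and commutes with $\partial_{r_i}$ and with $-\Delta_p+|p|^2$.

We apply this to $\chi(w-\bar w)$, where $\bar w(r,K)=\la w|r,K\ra$. It remains to treat $\bar w$. Let $K'$ be the kinetic energy of the $\ell'\ge\ell/3$ momenta with index outside $[\ell/4,3\ell/4]$. Differentiating the conditional density gives
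\[
\partial_K\bar w=\Big\la w\,\Big(\frac{\ell'/2-1}{K'}-\frac{\ell/2-1}K\Big)\,\Big|\,r,K\Big\ra.
\]
Since $K\ge K'$ and $K'$ is independent of $w$,
\begin{equation}\label{wbar}
\|\partial_K\bar w\|+\|\Theta^{-1}\bar w\|\le C\|w\|.
\end{equation}

\emph{Step 2. An elliptic problem.} We now use $(r,E)$ as coordinates. Let $\D$ and $\Delta$ be the gradient and Laplacian in $r$ along the hyperplane $\sum r_i=R$, at fixed $E$. Given $(R,E)$, the law of $r$ is proportional to $\Theta^{\ell/2-1}dr$. The operator
\[
\G=\Theta\Delta-\D\U\cdot\D
\]
is symmetric for this law. Let $v(r,E)$ be the solution with zero conditional mean of
\[
\G v=\bar w-\la w|R,E\ra.
\]

This solution exists and is smooth in all variables, up to $\Theta=0$. Indeed, the microcanonical surfaces are compact connected manifolds. On them, $\G$ is the action on functions radial in $p$ of the rotation invariant operator
\[
\frac1\ell\sum_{j,k}\big(p_j\D_k-(\D_k\U)\partial_{p_j}\big)^2+\sum_{i<j}(p_j\partial_{p_i}-p_i\partial_{p_j})^2,
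\]
where in this formula $\D_k$ is taken at fixed $p$. These vector fields span the tangent space where $p\ne0$. Where $p=0$ we have $\D\U\neq0$, and they span it together with their first commutators. H\"ormander's subelliptic estimate \cite{Ho}, locally uniform in $(R,E)$, gives existence and smooth dependence on the parameters. Finally, a smooth function radial in $p$ is a smooth function of $K\ge0$.

\emph{Step 3. Estimates.} We claim that on every surface in the support of $\chi$, for $s\in\{0,-1\}$ and every smooth $\phi$,
\begin{equation}\label{boch}
\|\Theta^{s+1}\D^2\phi\|+\|\Theta^{s+1/2}\D\phi\|\le C\|\Theta^s\G\phi\|.
\end{equation}
Here the norms are microcanonical, and $\D^2\phi$ carries the Hilbert--Schmidt norm.

To prove this, put $a=1+4s/\ell$ and use the measure $\Theta^{a\ell/2-1}dr$, with norm $|\cdot|_a$. The operator $\G_a=\Theta\Delta-a\D\U\cdot\D$ is symmetric for it. Since $\ell$ is large, integrations by parts produce no boundary terms. For any $\psi$,
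\begin{equation}\label{hardy}
a\int|\D\U|^2\psi^2=\int\Theta\,(\Delta\U)\,\psi^2+2\int\Theta\,\psi\,\D\U\cdot\D\psi.
\end{equation}
Let $\mathcal N^2=|\Theta\D^2\phi|_a^2+|\Theta^{1/2}\D\phi|_a^2$. Apply \eqref{hardy} to the components of $\D\phi$, and use $\Delta\U\le\delta_+\ell$. This gives
\[
\mathcal Y:=\big||\D\U|\,|\D\phi|\big|_a\le C\sqrt\ell\,\mathcal N.
\]
Since $\D\Theta=-2\D\U/\ell$, Bochner's formula reads
\begin{align*}
|\G_a\phi|_a^2={}&|\Theta\D^2\phi|_a^2+a\int\Theta\,\D^2\U(\D\phi,\D\phi)\\
&+\frac2\ell\int\Theta\big\{(\Delta\phi)\,\D\U\cdot\D\phi-\D^2\phi(\D\U,\D\phi)\big\}.
\end{align*}
Substitute $\Theta\Delta\phi=\G_a\phi+a\D\U\cdot\D\phi$, and drop the resulting square. By $V''\ge\delta_-$ we get
\[
c\mathcal N^2\le|\G_a\phi|_a^2+C\ell^{-1}\big(|\G_a\phi|_a+\mathcal N\big)\mathcal Y.
\]
Also $|\G_a\phi-\G\phi|_a\le4\mathcal Y/\ell$. For large $\ell$ these bounds give \eqref{boch}.

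By uniform convexity, $|\D\U|^2\ge2\delta_-(\U-\min\U)\ge c\ell-\delta_-\ell\Theta$. So \eqref{hardy}, with $s=-1$ and $\psi=1$, bounds the microcanonical mean of $\Theta^{-2}$ by a constant times that of $\Theta^{-1}$. Both are therefore bounded. Together with \eqref{wbar}, the case $s=-1$ of \eqref{boch} gives
\begin{equation}\label{v}
\|\D^2v\|_*+\|\D v\|_*\le C\|w\|.
\end{equation}

Let $\partial$ be one of $\partial_E$, $\partial_{r_1}$, $\partial_{r_{\ell+1}}$, in the coordinates $(r,E)$. It commutes with $\D$, and
\[
\G\partial v=\partial\bar w-(\partial\Theta)\Delta v+\D(\partial\U)\cdot\D v-\partial\la w|R,E\ra.
\]
The last term is constant on each surface and the left side has mean zero. So that term may be dropped when we bound the norm. For $j=1$ and $j=\ell+1$, the function $w$ does not depend on $r_j$, and hence $\partial_{r_j}\bar w=-V_j'\partial_K\bar w$. We also have $\partial_E\Theta=2/\ell$, $\partial_{r_j}\Theta=-2V_j'/\ell$ and $|\Delta v|\le\sqrt\ell\,|\D^2v|$. From \eqref{wbar}, \eqref{v} and \eqref{boch} with $s=0$, we obtain
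\begin{equation}\label{dv}
\|\Theta^{1/2}\D\partial_Ev\|_*\le C\|w\|,\qquad\|\Theta^{1/2}\D\partial_{r_j}v\|_*\le C\sqrt\ell\,\|w\|.
\end{equation}

\emph{Step 4. The decomposition.} Let $v_k$ and $v_{kj}$ be the components of $\D v$ and $\D^2v$. For $1\le i,j\le\ell$, set
\[
\phi_i=\sum_{k\le i}v_k,\qquad M_{ij}=\partial_j\phi_i=\sum_{k\le i}(v_{kj}-v_{k,j+1}),\qquad f=\chi\sum_{i=1}^\ell p_i\phi_i.
\]
Then $\sum_iM_{ii}=\Delta v$ and $\sum_i(V'_{i+1}-V_i')\phi_i=-\D\U\cdot\D v$. The fields $Z_1,\dots,Z_\ell$ preserve $R$ and $E$, so
\begin{equation}\label{dec}
\chi\G v=Lf-\gamma Sf-(Z_0+Z_{\ell+1})f-\chi\sum_i(p_i^2-\Theta)M_{ii}-\chi\sum_{i\ne j}p_ip_jM_{ij}.
\end{equation}
We write each term after $Lf$ as $\sum X_jF_j$ and estimate it.

The off-diagonal sum is $\sum_jp_j\sum_{i<j}p_i(M_{ij}+M_{ji})$, and its $j$-th term is odd in $p_j$. The $M_{ij}$ depend on $p$ only through $K$, and $\sum M_{ij}^2\le C\ell^2|\D^2v|^2$. So $\sum\|F_j\|^2\le C\ell^2\|w\|^2$, by \eqref{v}.

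For the diagonal sum, summation by parts and \eqref{grad} give, up to the sign,
\[
F_j=\chi\,p_jp_{j+1}\Big(\sum_{i\le j}M_{ii}-\frac j\ell\Delta v\Big),\qquad 1\le j<\ell.
\]
The inner sum telescopes:
\[
\sum_{i\le j}M_{ii}=\sum_{k\le j}(v_{kk}-v_{k,j+1}).
\]
Hence again $\sum\|F_j\|^2\le C\ell^2\|w\|^2$. The inner bonds of $Sf$ satisfy the same bound, because $X_jf=\chi(p_{j+1}\phi_j-p_j\phi_{j+1})$ and $\sum\phi_i^2\le\ell^2|\D v|^2$. In these three cases, Schwarz's inequality gives $\sum\|F_j\|\le C\ell^{3/2}\|w\|$.

Four boundary terms remain, coming from $Z_0$, $Z_{\ell+1}$, $X_0^2$ and $X_\ell^2$. Each equals $X_jF$, where $F$ is a constant times an outside momentum times a derivative of $f$. The derivative is taken in $r_1$, $r_{\ell+1}$, $p_1$ or $p_\ell$, in the original coordinates. For $j\in\{1,\ell+1\}$, the derivative in $r_j$ acts on $\phi_i$ as $\partial_{r_j}+V_j'\partial_E$. For $j\in\{1,\ell\}$, the derivative in $p_j$ acts on $\phi_i$ as $p_j\partial_E$, and it also produces the term $\chi\phi_j$. The derivatives of $\chi$ are bounded. For $\partial$ as in Step 3,
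\[
\Big\|\sum_ip_i\,\partial\phi_i\Big\|_*\le\ell\,\|\Theta^{1/2}\D\partial v\|_*.
\]
Since $|V_j'|+|p_j|\le C\sqrt\ell$, \eqref{v} and \eqref{dv} bound each of the four norms by $C\ell^{3/2}\|w\|$. Finally $f\in\Cy$, and all the $F_j$ belong to $\Cy'$. This proves Proposition \ref{p:poin}. \qed

\end{document}
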